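# Topological recursion quantizes Higgs bundles for every simple Lie group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple complex Lie group, and let $\Phi$ be a meromorphic $G$-Higgs field with simple turning points on a compact Riemann surface. For simply laced $G$ we prove that equivariant topological recursion on the cameral curve, completed by a Prym theta function, computes a $G$-connection with classical limit $\Phi$. Conversely, every generic $\hbar$-connection arises in this way. On the sphere the recursion gives its solutions and its isomonodromic tau function. Quantization commutes with folding by any finite group. This settles the remaining types $B,C,F,G$, where we show that the recursion with values in the group's own Cartan subalgebra gives the wrong answer.

## 1. Introduction

The quantum curve conjecture says that topological recursion (TR) [EO], applied to the spectral curve of a Higgs field $\Phi$, produces the solutions of a connection $\hbar d-L$ with $L=\Phi+O(\hbar)$. If the spectral curve has positive genus, TR must be completed by a theta function [EM, BoE]. The result is called *non-perturbative TR*.

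Alameddine and Hock [AH] ask whether this correspondence respects symmetries. Using the equivariant TR of [GKL], they treat rank two, a $\mathbb Z_2$ quotient and spectral curves of genus zero. They leave open general finite groups, higher rank, higher genus and the Flaschka–Newell hierarchy. The basic equivariant spectral curve is the cameral curve of a $G$-Higgs bundle, with its Weyl group action. The general question is therefore whether equivariant TR quantizes $G$-Higgs bundles.

### Best previous results

* **Quantization.** Bouchard and Eynard [BcE] treated a large class of genus zero spectral curves. Iwaki [Iw] treated Painlevé I, including its tau function, and [MO, EG] treated hyperelliptic curves. The most general theorem, due to Eynard, Garcia-Failde, Marchal and Orantin [EGMO], covers $GL_n$ over $\mathbb P^1$ with simple ramification. Over bases of higher genus, [DM] treats rank two by a differential variant of the recursion. Guo and Zhang [GZ] obtain quantum curves without apparent singularities for certain genus one curves.
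* **Integrability.** Non-perturbative TR is KP integrable [ABDKS].
* **The converse.** The correlators of a connection [BE, BEM1] are given by TR under a "topological type" hypothesis. It has been verified for classes of Lax pairs with genus zero spectral curve [IMS, BEM2].

### What is new

* Theorems A and B prove quantization for all simply laced groups and arbitrary poles. Theorem A allows a base curve of any genus.
* Theorem C proves the converse, and a formula for the isomonodromic tau function, with no topological type hypothesis and no restriction on the genus of the spectral curve.
* Theorem D proves compatibility with every finite symmetry group, and extends these results to the non-simply laced groups.

To my knowledge, Theorems A–C are new for every group outside type $A$. Theorem C(a), and Theorem A over a base of positive genus, appear to be new even for $SL_n$. As in [EGMO], all series in $\hbar$ are formal, and I make no claim about their summability.

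### Method and credits

We glue Airy parametrices into the bundle and evaluate a level one non-abelian theta function on the result. Several ideas are borrowed. Placing Witten–Kontsevich states at branch points goes back to [Gi, KO, DOSS], and Lemma 3 is a form of the Kac–Schwarz description of that state [KS]. Faltings [Fa] studied level one theta functions through cameral covers. Hao and Neitzke [HN] use a related abelianization of Virasoro blocks.

## 2. Statements

### 2.1 Higgs data

Unless stated otherwise, $G$ is simple, simply connected and simply laced. The invariant form $(\,,)$ gives the roots square length $2$, and identifies $\mathfrak h$ with $\mathfrak h^*$.

Let $C$ be a compact Riemann surface, $P$ a holomorphic $G$-bundle, $E=\operatorname{ad}P$, and $\Phi$ a meromorphic section of $E\otimes K_C$. Fix disjoint finite sets $D,R$ such that the poles of $\Phi$ lie in $D$ and $\Phi$ is regular semisimple on $C^\circ=C\setminus(D\cup R)$.

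On $C^\circ$ the centralizer $\mathfrak j$ of $\Phi$ is a bundle of Cartan subalgebras. Declaring the roots constant makes it a local system with monodromy in the Weyl group $W$. The *cameral curve* is the associated compact $W$-cover $\Sigma\to C$. Functions and forms with values in $\mathfrak j$, such as $\Phi$, are the same as equivariant $\mathfrak h$-valued ones on $\Sigma$. We call them *regular* where they are holomorphic on $\Sigma$. At each point, the regular forms are the annihilator of the regular functions under the residue pairing.

Let $\mathcal J$ be the sheaf of regular functions and $\mathsf H$ the space of global regular forms. Put $U=\mathsf H^*=H^1(C,\mathcal J)$. We assume:

**(H1)** At each $a\in R$ there are a coordinate $x$ centred at $a$ and a holomorphic frame in which
$$\Phi=\sum_{i=1}^r(e_i+xf_i)\,dx+\Phi_\perp .$$
Here $(e_i,h_i,f_i)$ are the $\mathfrak{sl}_2$-triples of pairwise orthogonal roots $\alpha_i$. The form $\Phi_\perp$ is holomorphic with values in $\mathfrak h_\perp=\bigcap\ker\alpha_i$, and only the roots $\pm\alpha_i$ vanish on $\Phi_\perp(a)$.

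**(H2)** $\mathcal J\subset E$ at the points of $D$.

A simple zero of the discriminant satisfies (H1), and (H2) can always be achieved by modifying $P$ at $D$ (Proposition 5).

We list a point of $R$ once for each of its triples, so that each $a\in R$ carries one triple $(e,h,f)$. Put $z=\sqrt x$ and $H_a=(e+xf)/z$. This is a flat section of $\mathfrak j$, odd in $z$, with $(H_a,H_a)=2$. At a point of $R$, the sheaf $\mathcal J$ is generated by $\mathfrak h_\perp$ and the $e_i+xf_i$. Hence $\mathcal J\subset E$ everywhere.

An *abelian connection* is a meromorphic connection $\nabla_0$ on $P$ that is holomorphic on $C^\circ$ and preserves $\mathfrak j$. Any two differ by a $\mathfrak j$-valued form. Write $\nabla_0=d-A_0$ in a holomorphic frame. We call $\nabla_0$ *regular* if $\operatorname{Res}_p(A_0,\xi)=0$ for all $p$ and all $\xi\in\mathcal J_p$. Any holomorphic connection yields a regular one: add the unique $\mathfrak j^\perp$-valued form that makes it preserve $\mathfrak j$.

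### 2.2 The recursion

Let $\Omega\in\mathfrak j\otimes\mathfrak j$ be dual to $(\,,)$. Fix a symmetric $\mathfrak j\boxtimes\mathfrak j$-valued bidifferential $B$ that is regular apart from the pole $\Omega\,dx\,dx'/(x-x')^2$ on the diagonal of $C$. Averaging a Bergman kernel of $\Sigma$ over $W\times W$ produces one.

A superscript $a$ denotes pairing with $H_a$ in a variable near $a$. Set $\omega_{0,1}=\Phi$, $\omega_{0,2}=B$, and
$$\omega_{g,n+1}(x_0,I)=-\sum_{a\in R}\operatorname*{Res}_{x=a}\frac{\int_a^xB^a(x_0,\cdot)}{4\,\Phi^a(x)}\Big[\omega^{aa}_{g-1,n+2}(x,x,I)+{\sum}'\,\omega^a_{g_1,|I_1|+1}(x,I_1)\,\omega^a_{g_2,|I_2|+1}(x,I_2)\Big].\tag{1}$$
The primed sum is over $g_1+g_2=g$ and $I_1\sqcup I_2=I$, omitting the terms that contain $\omega_{0,1}$. In $B^{aa}(x,x)$ the pole $2\,dx\,dx'/(x-x')^2$ is subtracted. For $SL_n$, formula (1) is the Eynard–Orantin recursion of the spectral curve, written in terms of odd parts.

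Above each point of $C$ fix a parameter $z$ on $\Sigma$, a power of which is a coordinate on $C$. A *source* $\gamma=(\gamma_p)$ is a finite collection of $\mathfrak j$-valued polynomials in $z^{-1}$ without constant term. Put
$$\oint_\gamma\omega=\sum_p\operatorname{Res}_p(\gamma_p,\omega),\qquad B\gamma=\oint_\gamma B,\qquad B(\gamma,\gamma')=\oint_\gamma B\gamma'.$$
By Cauchy's formula, $B\gamma$ is regular apart from the polar parts $-d\gamma_p$. Restricting $\oint_\gamma$ to $\mathsf H$ gives a class $[\gamma]\in U$. In generating functions, sources have formal coefficients.

Let $\mathcal P$ be the span of the sources $z^{-k}H_a$, with $a\in R$ and $k>0$ odd. Lemma 4 shows that $\omega_{g,n}=B^{\otimes n}F_{g,n}$ for $2g-2+n>0$, with $F_{g,n}\in\mathcal P^{\otimes n}$ symmetric. For $t\in\mathcal P^*$ set
$$Z(t)=\exp\sum_{n\ge1,\ 2g-2+n>0}\frac{\hbar^{2g-2+n}}{n!}F_{g,n}(t,\dots,t).$$
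Given a function $\Theta$ on $U$, the *non-perturbative partition function* of a source supported away from $R$ is
$$\mathcal Z(\gamma)=e^{B(\gamma,\gamma)/2}\;Z\big(B(\gamma,\cdot)+\partial\big)\,\Theta(u)\big|_{u=[\gamma]}.\tag{2}$$
The notation means that the linear function $t(q)$, for $q\in\mathcal P$, is replaced by the operator $B(\gamma,q)+\partial_{[q]}$.

For a kernel normalized on $A$-cycles, $\partial_{[q]}=\frac1{2\pi i}\sum_j\big(\oint_{B_j}Bq\big)\partial_{u_j}$. So (2) is the partition function of [EM, BoE], without the factor $e^{\oint_\gamma\Phi/\hbar}$ and without the closed free energies, which cancel in our ratios.

### 2.3 Correlators of a connection

Let $\mathcal L$ be the ample generator of the Picard group of the stack of $G$-bundles on $C$. Fix a section $\theta$ of $\mathcal L$ with $\theta(P)\neq0$. Let $V$ be the irreducible level one vacuum module of $\hat{\mathfrak g}$, with vacuum $\mathbf 1$ and bracket $[\hat\xi,\hat\eta]=\widehat{[\xi,\eta]}+\operatorname{Res}(d\xi,\eta)$.

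Choose frames of $P$ near a nonempty finite set $S$. For a connection $\nabla=d-A$ with poles in $S$, put
$$J(\xi)=\hat\xi+\operatorname{Res}(A,\xi),\qquad\text{so that}\qquad[J(\xi),J(\eta)]=J([\xi,\eta])+\operatorname{Res}(\nabla\xi,\eta).$$
We use three standard facts [KNR, LS, TUY, FB].

**(F1)** Regluing at $S$ defines an action of the affine algebras on sections of $\mathcal L$ over framed bundles, and $\theta$ generates a copy of $V^{\otimes S}$. Evaluation at $P$ is a functional $\langle\cdot\rangle$ on $V^{\otimes S}$, the *conformal block*, which we normalize by $\langle\mathbf 1\rangle=1$. It vanishes on the image of $\sum_{p\in S}J_p(\xi)$ for every section $\xi$ of $E$ with poles in $S$. Adding a point carrying $\mathbf 1$ does not change it.

**(F2)** There are symmetric meromorphic $E$-valued forms $\langle J(x_1)\cdots J(x_n)v\rangle$ whose expansions at $S$ are given by the action of the $J(\xi)$ on $v$. Their other poles lie on the diagonals. There, for flat sections $\xi,\eta$,
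$$J_\xi(x)J_\eta(y)\sim\frac{(\xi,\eta)}{(x-y)^2}+\frac{J_{[\xi,\eta]}(y)}{x-y}.$$

**(F3)** Let $Y$ map components in a new frame at $p$ to components in the old frame. Its lift $\hat Y$ to $V$ satisfies $\hat Y\hat\eta\hat Y^{-1}=\widehat{\operatorname{Ad}_Y\eta}+\operatorname{Res}(Y^{-1}dY,\eta)$, so it intertwines the operators $J$ of the two frames. The bundle reglued by $Y$ has a block proportional to $\langle\hat Y\,\cdot\rangle$. If $Y$ is holomorphic, then $\hat Y\mathbf 1=\mathbf 1$.

The connection $\nabla+\langle J(x)\mathbf 1\rangle$ is holomorphic, so regular abelian connections exist.

If $\nabla$ preserves $\mathfrak j$, its *correlators* $W_n$ are the cumulants of the forms $\langle J(x_1)\cdots J(x_n)\mathbf 1\rangle$, restricted to $\mathfrak j$.

On $\mathbb P^1$ we fix an affine coordinate and identify forms with their coefficients. There $\theta$ is unique up to scale, and for trivial $P$ the block is the projection onto the vacuum. For $\nabla=d-L/\hbar$ and flat sections $\xi_i=\xi_i(x_i)$, this gives
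$$W_1=\frac{(L,\xi_1)}{\hbar},\qquad W_2=\frac{(\xi_1,\xi_2)}{x_{12}^2},\qquad W_3=\frac{([\xi_1,\xi_2],\xi_3)}{x_{12}x_{13}x_{23}},\qquad\dots$$
with $x_{ij}=x_i-x_j$. For $SL_n$ these are, up to sign conventions, the determinantal correlators of [BE].

### 2.4 The theorems

Assume (H1), (H2) and $\theta(P)\ne0$, and fix a regular abelian connection $\nabla_0$.

**Theorem A (quantization).**

(a) There is a unique formal deformation $P_\hbar$ of $P$, obtained by regluing at $R$, on which $\hbar\nabla_0-\Phi$ is holomorphic at $R$.

(b) The restriction of $\theta$ to the Prym variety is represented by a classical theta function $\Theta$ on $U$, independent of $\hbar$. With this $\Theta$, the correlators of $\nabla=\nabla_0-\Phi/\hbar$ on $P_\hbar$ are those of non-perturbative TR:
$$\exp\sum_{n\ge1}\frac1{n!}\oint_\gamma\!\cdots\!\oint_\gamma W_n=e^{\oint_\gamma\Phi/\hbar}\,\frac{\mathcal Z(\gamma)}{\mathcal Z(0)}.\tag{3}$$

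On $\mathbb P^1$, take a weight $\mu$ and a path from $y$ to $x$ in $C^\circ$. The *wave function* $\psi_\mu(x,y)$ is the right side of (3) with $\oint_\gamma=\int_y^x(\mu,\cdot)$ and with the diagonal pole subtracted in $B(\gamma,\gamma)$.

**Theorem B (quantum curve).** Let $C=\mathbb P^1$ and let $P$ be trivial. Then $\nabla=d-L/\hbar$, where $L=\Phi+O(\hbar)$ is a series of rational $\mathfrak g$-valued forms with poles only in $D$. Let $\Psi$ be a $G$-valued WKB solution of $\hbar\Psi'=L\Psi$.

(a) If $v_\mu$ is a weight vector of a minuscule representation, with dual covector $v_\mu^*$, then
$$\psi_\mu(x,y)=v_\mu^*\,\Psi(y)^{-1}\Psi(x)\,v_\mu.$$

(b) If $\alpha$ is a root, $(e_\alpha,e_{-\alpha})=1$ and $E_{\pm\alpha}=\operatorname{Ad}_\Psi e_{\pm\alpha}$, then
$$\psi_\alpha(x,y)=\Big(E_\alpha(x),\ E_{-\alpha}(y)+\hbar^{-2}(x-y)^2\big(L(y),E_{-\alpha}(y)\big)L(x)\Big).$$

In both cases $\psi$ is the pairing of a flat section with a rational covector, so it solves a scalar equation with rational coefficients. In case (a), if the spectral curve $\det(\eta-\Phi)=0$ is irreducible, this covector is cyclic and the equation has that curve as its classical limit. Case (b) includes $E_8$.

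**Theorem C (converse and tau function).** Suppose that at each point of $D$ the field $\Phi$ has a pole with regular semisimple leading coefficient. Let $\nabla'=d-L/\hbar$, with $L=\Phi+O(\hbar)$, be *any* connection on a formal deformation of $P$. Assume that the poles of $L$ are bounded by those of $\Phi$, and that the polar parts of its eigenvalues do not depend on $\hbar$.

(a) There are $v\in\hbar U[[\hbar]]$ and $\nu\in\mathsf H[[\hbar]]$ such that (3) and Theorem B hold for $\nabla'$, with $\Theta(u)$ replaced by $e^{\nu(u)}\Theta(u+v)$. The correlators are taken on the Cartan subbundle given by WKB diagonalization.

(b) Let $C=\mathbb P^1$ and let $P$ be trivial. Let $\mathbf t$ denote the irregular times and pole positions, and let $Q_p(\mathbf t)$ be the singular part of $\int\Phi$ at $p$. Put $\gamma_p(s)=\big(Q_p(\mathbf t)-Q_p(\mathbf t+\hbar s)\big)/\hbar$. Then, as a power series in $s$, the Jimbo–Miwa–Ueno tau function of $\nabla'$ satisfies
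$$\frac{\tau(\mathbf t+\hbar s)}{\tau(\mathbf t)}=e^{\oint_{\gamma(s)}\Phi/\hbar}\,\frac{\mathcal Z(\gamma(s))}{\mathcal Z(0)}.$$

In particular, Theorem C applies to an ordinary rational system $\hbar\Psi'=\Phi\Psi$.

**Theorem D (folding).** Let a finite group $\Gamma$ act compatibly on $C$ and on the Lie algebra bundle $E$, by inner or outer automorphisms. Suppose it preserves $D$, $\Phi$, $\nabla_0$ and $B$. (Invariance of the last two can be arranged by averaging.)

(a) The connection $\nabla$ is $\Gamma$-equivariant. In Theorem B, $L$ can be chosen with the same symmetry as $\Phi$.

(b) If $\Gamma$ acts freely on $C\setminus D$, then over $(C\setminus D)/\Gamma$ the quotient of $\nabla$ is the quantization of the quotient data. The recursion on the quotient pulls back to the equivariant recursion, that is, to (1) with kernel $\sum_{\sigma\in\Gamma}(1\times\sigma)^*B$ and one residue per orbit.

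(c) Let $\mathfrak k$ be of type $B_n$, $C_n$, $F_4$ or $G_2$. Realize it as the fixed algebra of a diagram automorphism of $\mathfrak g=D_{n+1}$, $A_{2n-1}$, $E_6$ or $D_4$, respectively. Let $\Phi$ be a $\mathfrak k$-Higgs field with simple discriminant zeros and regular semisimple leading coefficients. Then it satisfies (H1) and (H2) for $\mathfrak g$, and for invariant $\nabla_0$ its quantization is a $\mathfrak k$-connection. Theorems A–C therefore hold for $\mathfrak k$, with the recursion taking values in the Cartan subalgebra of $\mathfrak g$.

(d) This enlargement cannot be omitted. Suppose $C=\mathbb P^1$ and $\Phi$ has turning points for both long and short roots of $\mathfrak k$. Then (3) fails for the recursion with values in the Cartan subalgebra of $\mathfrak k$, for every $B$, every $\Theta$ and every normalization of the invariant form.

Part (b) extends the folding theorem of [AH] to any finite group, rank and genus, up to the normalization of $\hbar$. For the symmetry $(x\mapsto-x,\ \operatorname{Ad}\sigma_1)$, Theorems B, C and D(a) give the Lax matrices and tau functions of the Flaschka–Newell hierarchy for generic initial data.

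## 3. The quantum connection

Work at $a\in R$ in the frame of (H1). The connection with matrix $-\sum_ih_i\,dx/(4x)$ is abelian and regular at $a$. It differs from $\nabla_0$ by a regular form, which equals $d\xi$ for some $\xi\in\mathcal J_a$. The holomorphic gauge transformations $e^{\pm\xi}$ fix $\Phi$. We may therefore assume
$$A_0=-\sum_ih_i\,\frac{dx}{4x}.\tag{4}$$

Put $\zeta=2z^3/(3\hbar)$. Airy's equation $\hbar^2\chi''=x\chi$ has the formal solutions
$$\chi_\pm=x^{-1/4}e^{\pm\zeta}\sum_{k\ge0}c_k(\pm\zeta)^{-k},\qquad c_0=1.$$
Let $\Psi_{\rm Ai}$ be the matrix with columns $(\chi_\pm,\hbar\chi_\pm')$, and let $\Psi_0$ have columns $(x^{-1/4},\pm x^{1/4})e^{\pm\zeta}$. Then
$$\Psi_{\rm Ai}'=\frac{e+xf}{\hbar}\Psi_{\rm Ai},\qquad\Psi_0'=\Big(\frac{e+xf}{\hbar}-\frac h{4x}\Big)\Psi_0 .$$
The matrix $\Psi_{\rm Ai}\Psi_0^{-1}$ is even in $z$ and equals $1$ modulo $\hbar$. Its determinant is $1$ because the Wronskian is constant. So it lies in $SL_2(\mathbb C[x^{\pm1}][[\hbar]])$.

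Let $M$ be the product of its images in the commuting root subgroups at $a$. Reglue $P$ by $Y=M^{-1}$. In the new frame, which we call the *Airy frame*, we have $\nabla=d-\Phi/\hbar$. This proves existence in Theorem A(a). Uniqueness is part (i) of the next lemma.

**Lemma 1.** Consider connections near $a$ with holomorphic matrix $A=\Phi/\hbar+A_1+\hbar A_2+\cdots$.

(i) A meromorphic gauge transformation $Y\equiv1\pmod\hbar$ between two such connections is holomorphic.

(ii) Every such connection is holomorphically gauge equivalent to $d-\Phi/\hbar$.

*Proof.* By (H1), $\Phi(a)$ is a regular element, so $\operatorname{ad}\Phi$ has constant rank. Its kernel on $E$ is $\mathcal J$, and its image consists of the holomorphic forms orthogonal to $\mathfrak j$.

(i) Let $Y=\exp(\hbar^k\eta+\cdots)$ with $k\ge1$. It suffices to show that $\eta$ is holomorphic, since we can then remove it and increase $k$. At order $\hbar^{k-1}$ we find that $[\eta,\Phi]$ is holomorphic. After removing a holomorphic factor, we may thus assume that $\eta$ is $\mathfrak j$-valued.

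Write $Y=\exp(\hbar^{k+1}\eta_1+\cdots)\exp(\hbar^k\eta)$. At order $\hbar^k$, the form $d\eta+[\eta,A_1]+[\eta_1,\Phi]$ is holomorphic. Pairing with any $\xi\in\mathcal J_a$ gives $\operatorname{Res}(d\eta,\xi)=0$. Hence $\eta$ is regular, and so holomorphic.

(ii) Suppose $A=\Phi/\hbar+\hbar^k\tilde A+\cdots$ with $k\ge0$. The projection of $\tilde A$ to $\mathfrak j$ is regular, so it is the flat derivative of some $\xi\in\mathcal J_a$. The gauge transformation $\exp(-\hbar^k\xi)$ makes $\tilde A$ orthogonal to $\mathfrak j$. Then $\tilde A=[\Phi,\eta]$ with $\eta$ holomorphic, and $\exp(\hbar^{k+1}\eta)$ removes it. Now iterate. ∎

## 4. The classical block

From now on, $J$ refers to $\nabla_0$ unless we say otherwise.

**Lemma 2.** There is a theta function $\Theta$ on $U$ such that, for all sources, including those meeting $D\cup R$,
$$\langle e^{J(\gamma)}\mathbf 1\rangle=e^{B(\gamma,\gamma)/2}\,\Theta([\gamma]).\tag{5}$$

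*Proof.* Let $W_n^0$ be the correlators of $\nabla_0$ on $P$. For $\xi\in\mathcal J_p$ we have $J(\xi)\mathbf 1=0$, because $\xi$ is holomorphic and $\nabla_0$ is regular. So $W^0_n$ is regular at $D\cup R$ in each variable.

Since $\mathfrak j$ is abelian, (F2) shows that the cumulants have no diagonal poles, except that $W_2^0$ has the same pole as $B$. Hence $W_n^0-\delta_{n2}B\in\operatorname{Sym}^n\mathsf H$. Define the formal series
$$\log\Theta(u)=\sum_{n\ge1}\frac1{n!}(W_n^0-\delta_{n2}B)(u,\dots,u).$$
The operators $J(\gamma)$ commute, and their moments are iterated residues of the correlation functions. This proves (5).

It remains to show that $\Theta$ is a theta function. Represent $U$ by a space of sources at one point of $C^\circ$. Regluing $P$ by $e^\gamma$ along a small circle gives a holomorphic family of Higgs bundles $(P_u,\Phi)$, $u\in U$. The commuting operators $J(\gamma)$ lift the translations of $U$ to the pullback of $\mathcal L$, and so trivialize it. In this trivialization $\theta(P_u)$ is an entire function, and by (F1) its Taylor series is (5). Thus $\Theta$ is entire. Expanding instead at any $u$ with $\Theta(u)\neq0$ gives
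$$\partial^n\log\Theta(u)=W_n^0(P_u)-\delta_{n2}B\qquad(n\ge2).\tag{6}$$
These cumulants do not depend on the choice of connection.

Let $\mathcal Q\subset\mathcal J$ be the sheaf of sections with values in $2\pi i$ times the root lattice. Let $\Lambda$ be the image of $H^1(C,\mathcal Q)$ in $U$. By Hodge theory on $\Sigma$ it is a full lattice, and $U/\Lambda$ is the Prym variety. Since $\exp\mathcal Q=1$, the isomorphism class of $(P_u,\Phi)$ is $\Lambda$-periodic. By (6), so is the Hessian of $\log\Theta$. Therefore, for each $\lambda\in\Lambda$, the ratio $\Theta(u+\lambda)/\Theta(u)$ is the exponential of an affine function. This is the classical definition of a theta function. ∎

## 5. Proof of Theorem A(b)

By (F3), the correlators on $P_\hbar$ are obtained from the block of $P$ by replacing the vacuum at $R$ with
$$\Xi=\bigotimes\hat M^{-1}\mathbf 1=\mathbf 1+O(\hbar).$$

In the frame of (4), for odd $k$, put
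$$b^a_k=J(z^kH_a)=e_{(k-1)/2}+f_{(k+1)/2},$$
where $X_n=\widehat{Xx^n}$. Then $[b^a_k,b^a_l]=k\delta_{k+l,0}$, and $b^a_k\mathbf 1=0$ for $k>0$. Let $\mathcal F\cong\operatorname{Sym}\mathcal P$ be the Fock space that these operators generate from $\mathbf 1$. Write $b^a(x)=\sum_kb^a_kz^{-k-2}$.

**Lemma 3.** We have $\Xi\in\mathcal F[[\hbar]]$. Moreover, the series
$$\lim_{x'\to x}\Big[\Big(b^a(x')+\frac{2z'}\hbar\Big)\Big(b^a(x)+\frac{2z}\hbar\Big)-\frac2{(x'-x)^2}\Big]\,\Xi\tag{7}$$
contains no negative powers of $x$.

*Proof.* Each root subalgebra $\widehat{\mathfrak{sl}}_2$ acts at level one. This is where we use that $G$ is simply laced. It generates its basic module from $\mathbf 1$, and by the Lepowsky–Wilson theorem [LW] that module is irreducible under the $b^a_k$. Different triples at one point commute. Hence $\Xi\in\mathcal F[[\hbar]]$.

The field $b^a+2z/\hbar$ is the current $J_{H_a}$ of the connection $\nabla$. Pass to the Airy frame by (F3). The vector $\Xi$ becomes $\mathbf 1$, and the field becomes $j_X+(X,A)$. Here $j$ is the standard current, $A=(e+xf)/\hbar$, and $X=\operatorname{Ad}_MH_a$ satisfies $X'=[A,X]$ and $(X,X)=2$. The operator product expansion evaluates the limit in (7) as
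$$:\!j_Xj_X\!:+\,j_{[X',X]}-\tfrac12(X',X')+2(X,A)j_X+(X,A)^2 .$$
In $\mathfrak{sl}_2$ we have
$$[X',X]=4A-2(A,X)X,\qquad(X',X')=-4(A,A)+2(A,X)^2.$$
So the expression equals $:\!j_Xj_X\!:+\,4j_A+2(A,A)$.

At level one, $e_{-1}^2\mathbf 1=0$. The equivariant quadratic map $X\mapsto X_{-1}^2\mathbf 1$ therefore kills the five-dimensional summand of $\operatorname{Sym}^2\mathfrak{sl}_2$, and depends only on $(X,X)$. Hence $:\!j_Xj_X\!:\,=\,:\!j_hj_h\!:$. Since $A$ is holomorphic, all three terms give power series in $x$ when applied to $\mathbf 1$. ∎

Define a linear map $\mathcal G:\mathcal F\to\mathbb C[\mathcal P^*]$ by
$$\mathcal G\big(e^{J(q)}\mathbf 1\big)=e^{B(q,q)/2+t(q)},\qquad q\in\mathcal P.$$

**Lemma 4.** The stable $\omega_{g,n}$ lie in $B^{\otimes n}\operatorname{Sym}^n\mathcal P$, and $\mathcal G\Xi=c(\hbar)Z$ with $c=1+O(\hbar)$.

*Proof.* Let $\delta(x)$ be the derivation of $\mathbb C[\mathcal P^*]$ that sends the linear function $t(q)$ to $(Bq)(x)$. Let $t^a(x)$ be the regular odd formal form determined by $\operatorname{Res}z^{-k}t^a=t(z^{-k}H_a)$. Then $\delta(x')t^a(x)=B^a(x',x)$, expanded at $x=a$.

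We claim that $\mathcal G$ turns $b^a(x)\,dx$ into $t^a(x)+\delta^a(x)$. The latter operator multiplies $e^{B(q,q)/2+t(q)}$ by $t^a+(Bq)^a$. For $k>0$, compare modes:

* Pairing with $q'=z^{-k}H_a$ gives $t(q')+B(q',q)$. This is differentiation along $q'$, which is the action of $b^a_{-k}$.
* Pairing with $z^kH_a$ gives $-\operatorname{Res}(z^kH_a,dq)=[b^a_k,J(q)]$. This is the action of $b^a_k$.

This proves the claim.

Put $F=\log\mathcal G\Xi=O(\hbar)$. Since $\Phi^a=2z\,dx$, Lemma 3 says that
$$\big(\Phi^a/\hbar+t^a+\delta^aF\big)^2+\delta^a\delta^aF+B^{aa}(x,x)$$
is a holomorphic quadratic differential in $x$. Define
$$w_n=\delta(x_1)\cdots\delta(x_n)F\big|_{t=0}+\delta_{n2}B+\delta_{n1}\Phi/\hbar .$$
Apply $\delta(x_1)\cdots\delta(x_n)$ to the constraint and set $t=0$. We find that
$$w^{aa}_{n+2}(x,x,I)+\sum_{I_1\sqcup I_2=I}w^a_{|I_1|+1}(x,I_1)\,w^a_{|I_2|+1}(x,I_2)\quad\text{is holomorphic at }a.\tag{8}$$

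A holomorphic quadratic differential divided by $\Phi^a$ is regular. So for $m\ge1$, the coefficient of $\hbar^{m-1}$ in (8) determines the polar part of $[\hbar^m]w^a_{n+1}$: it equals that of the remaining terms divided by $-2\Phi^a$.

In each variable, $[\hbar^m]w_{n+1}$ lies in $B\mathcal P$. Every $\omega=Bq$ has polar part $-dq$, and integration by parts gives
$$\omega(x_0)=\tfrac12\sum_a\operatorname*{Res}_{x=a}\Big(\int_a^xB^a(x_0,\cdot)\Big)\omega^a(x).$$
Together these two facts are exactly recursion (1), with $m$ in place of $2g-2+n$. The initial values are $[\hbar^0]w_n=\delta_{n2}B$. By induction on $m$, we get $w_n=\sum_g\hbar^{2g-2+n}\omega_{g,n}$. Since $B$ is injective on $\mathcal P$, it follows that $F-F(0)=\log Z$. ∎

We can now finish. Let $\gamma$ be supported away from $R$, and let $q\in\mathcal P$. By (5),
$$\langle e^{J(\gamma)}e^{J(q)}\mathbf 1\rangle=e^{B(\gamma,\gamma)/2}\,e^{B(q,q)/2+B(\gamma,q)+\partial_{[q]}}\,\Theta(u)\big|_{u=[\gamma]}.$$
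By linearity and Lemma 3,
$$\langle e^{J(\gamma)}\Xi\rangle=e^{B(\gamma,\gamma)/2}\,(\mathcal G\Xi)\big(B(\gamma,\cdot)+\partial\big)\Theta(u)\big|_{u=[\gamma]}.$$
By Lemma 4 this equals $c(\hbar)\mathcal Z(\gamma)$. Divide by the value at $\gamma=0$. Passing from $\nabla_0$ to $\nabla$ adds $\oint_\gamma\Phi/\hbar$ to $J(\gamma)$. This proves (3). ∎

## 6. Proof of Theorem B

Since $H^1(\mathbb P^1,\mathcal O)=0$, the trivialization of $P$ extends to $P_\hbar$. In this global frame $\nabla=d-L/\hbar$, with $L$ as claimed.

Near $y\in C^\circ$, choose a $\nabla_0$-flat frame in which $\mathfrak j=\mathfrak h$. Let $Y$ be the change from it to the global frame. Then $\Psi=Y\exp(\int\Phi/\hbar)$ is a WKB solution.

Put $\epsilon=x-y$. Integration from $y$ to $x$ against $\mu$ is given by the source $\gamma(x')=\mu\sum_{k\ge1}\epsilon^k/\big(k(x'-y)^k\big)$. By (3) and (F3), $\mathcal Z(\gamma)/\mathcal Z(0)$ is the vacuum component of $\hat Y\Pi_\mu$, where
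$$\Pi_\mu=\exp\Big(\sum_{k\ge1}\frac{\mu_{-k}\epsilon^k}{k}\Big)\mathbf 1 .$$
We evaluate it in the lattice realization of the level one modules [FK, DL].

(a) The minuscule representation and its dual are the lowest energy subspaces of two level one modules. Their intertwining operator $\mathcal Y$ with values in $V$ can be normalized so that
$$\epsilon^{(\mu,\mu)}\mathcal Y(v_\mu,\epsilon)v_\mu^*=\Pi_\mu,$$
and it satisfies $[X_n,\mathcal Y(v,\epsilon)]=\epsilon^n\mathcal Y(Xv,\epsilon)$. Exponentiating this relation gives
$$\hat Y\,\mathcal Y(v,\epsilon)v^*=\mathcal Y\big(Y(x)v,\epsilon\big)\,Y(y)v^*.$$
The vacuum component of $\epsilon^{(\mu,\mu)}\mathcal Y(v,\epsilon)v^*$ is an invariant pairing. By our normalization it is the canonical one. Therefore $\mathcal Z(\gamma)/\mathcal Z(0)=v_\mu^*Y(y)^{-1}Y(x)v_\mu$.

(b) Here $\Pi_\alpha=\epsilon^2j_{e_\alpha}(\epsilon)(e_{-\alpha})_{-1}\mathbf 1$. So, with $\xi_\pm=\operatorname{Ad}_Ye_{\pm\alpha}$,
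$$\frac{\mathcal Z(\gamma)}{\mathcal Z(0)}=\epsilon^2\langle J_{\xi_+}(x)J_{\xi_-}(y)\mathbf 1\rangle=\big(\xi_+(x),\xi_-(y)\big)+\epsilon^2(A_0,\xi_+)(x)\,(A_0,\xi_-)(y).$$
Here $A_0$ is the matrix of $\nabla_0$ in the global frame. It differs from $L/\hbar$ by a section of $\mathfrak j$, which is orthogonal to $\xi_\pm$.

Multiplying by the exponential prefactor gives both formulas near $x=y$. They extend to all paths by analytic continuation of each coefficient in $\hbar$. ∎

## 7. Proof of Theorem C

(a) Near any point of $C\setminus R$, choose a frame in which $\Phi$ is $\mathfrak h$-valued. On the root spaces $\operatorname{ad}\Phi$ is invertible, with inverse vanishing to the order of the pole of $\Phi$. So the root components of $L$ can be removed, order by order, by a holomorphic gauge transformation $\equiv1\pmod\hbar$. This transformation is unique up to one with values in the maximal torus.

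We obtain a unique $\nabla'$-invariant bundle $\mathfrak j'$ of Cartan subalgebras deforming $\mathfrak j$. The roots identify $\mathfrak j'$ with $\mathfrak j[[\hbar]]$. Regard $\Phi$ as $\mathfrak j'$-valued, and put $\nabla_0'=\nabla'+\Phi/\hbar$. This connection contains no negative powers of $\hbar$.

The connection $\nabla_0'$ is holomorphic at $D$. Indeed, the diagonalized matrix is a conjugate of $L$ plus a holomorphic term. Such a term does not change the polar parts of the eigenvalues, and by hypothesis these are the polar parts for $\Phi$.

At $a\in R$, Lemma 1(ii) gives a frame in which $\nabla'=d-\Phi/\hbar$. Undo the Airy gluing there. By the uniqueness of $\mathfrak j'$, the field $\Phi$ and the connection $\nabla_0'$ then take the forms (H1) and (4).

We have produced a Higgs bundle $(P'',\Phi)$ over $\mathbb C[[\hbar]]$ with a regular abelian connection, and its quantization is $\nabla'$. It is locally isomorphic to $(P,\Phi)$ by maps $\equiv1\pmod\hbar$. The automorphisms of $(P,\Phi)$ of this kind form the sheaf $\exp(\hbar\mathcal J[[\hbar]])$. Hence $P''=P_v$ for some $v\in\hbar H^1(C,\mathcal J)[[\hbar]]$.

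The proof of (5) and Sections 5–6 apply unchanged over $\mathbb C[[\hbar]]$. By (6), the function that replaces $\Theta$ is a constant multiple of $e^{\nu(u)}\Theta(u+v)$, for some $\nu$. This proves (a).

(b) At each $p\in D$, choose a frame in which $\mathfrak j'=\mathfrak h$ and $\nabla_0'=d$. Reglue by $e^{\gamma_p(s)}$. The new bundle is a formal deformation of the trivial bundle, so it is trivial. Let $Y_p(x,s)$ be the holomorphic change from the new frame at $p$ to a global frame. The formal solution at $p$ becomes
$$\Psi_p=Y_p\,e^{-\gamma_p+\int\Phi/\hbar}=N_p\,e^{T_p},\qquad T_p=Q_p(\mathbf t+\hbar s)/\hbar,$$
where $N_p$ is a power series in the local coordinate.

Off $D$, the bundle and the connection do not depend on $s$. So $\nabla'$ extends to a flat connection in $(x,s)$. In the global frame its matrix is rational in $x$, with polar part at $p$ equal to that of $N_p\,dT_p\,N_p^{-1}$. Its flatness is the system of isomonodromy equations of [JMU].

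Let $\tilde\tau(s)=\langle e^{J(\gamma(s))}\mathbf 1\rangle$, formed with the block and the currents of $\nabla'$. By (a), this is the right side of the claimed formula. By (F3),
$$d_s\log\tilde\tau=\sum_p\operatorname{Res}_p(W_1,d_s\gamma_p),$$
where $W_1$ belongs to the deformed connection.

Near $p$, $W_1$ is the $\mathfrak h$-component of $\Psi_p^{-1}\partial_x\Psi_p$, and hence of $N_p^{-1}\partial_xN_p+\partial_xT_p$. Also $d_s\gamma_p=-d_sT_p$. The form $(\partial_xT_p,d_sT_p)\,dx$ is a product of two polar parts, so it has no residue. Therefore
$$d_s\log\tilde\tau=-\sum_p\operatorname{Res}_p\big(N_p^{-1}\partial_xN_p,\ d_sT_p\big)\,dx .$$
This is the Jimbo–Miwa–Ueno one-form, and $\tilde\tau(0)=1$. ∎

## 8. Proof of Theorem D

(a) An element of $\Gamma$ carries $\operatorname{ad}P_\hbar$ to another extension across $R$ with the property in Theorem A(a). By Lemma 1(i) the two extensions agree.

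In the setting of Theorem B, $\Gamma$ then acts on the trivial bundle through a homomorphism to $\operatorname{Aut}(\mathfrak g)(\mathbb C[[\hbar]])$. Since $H^1(\Gamma,\mathfrak g)=0$, a constant gauge transformation makes this homomorphism independent of $\hbar$.

(b) The quotient map is a local isomorphism at $R$, where both the gluing and the residues in (1) take place. The summed kernel descends to the quotient. There it has the required diagonal pole and is otherwise regular. Both claims follow, the second by induction on $2g-2+n$.

(c) The roots of $\mathfrak g$ restrict onto the roots of $\mathfrak k$. The fibres of this map are the orbits of the diagram automorphism, and each consists of pairwise orthogonal roots. A root triple of $\mathfrak k$ is the sum of the triples in the corresponding orbit.

It follows that regular semisimple elements of $\mathfrak k$ stay regular in $\mathfrak g$, which gives (H2). The normal form of Proposition 5(i) for $\mathfrak k$ is (H1) for $\mathfrak g$, with $r$ the size of the orbit. Now apply (a) to the diagram automorphism.

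(d) Take any invariant form on $\mathfrak k$. At a turning point $a$, let $H=(e+xf)/z$, and define $\kappa_a$ by $(H,H)=2\kappa_a$.

In the Airy frame, the flat section deforming $H$ is $X=H+\hbar z^{-3}h/4+O(\hbar^2)$, as one checks from $\hbar X'=[e+xf,X]$. Since $(X,X)=(H,H)$,
$$(H,X)=2\kappa_a-\tfrac12(X-H,X-H)=2\kappa_a-\frac{\kappa_a\hbar^2}{16z^6}+O(\hbar^3).$$
The correlator $W_1$ evaluated on $H$ is $z(H,X)\,dx/\hbar$ plus the pairing of $X$ with a holomorphic form. So its coefficient of $\hbar$ is
$$\big(-\tfrac{\kappa_a}{16}z^{-5}+O(z^{-3})\big)dx.$$

In recursion (1) for $\mathfrak k$, we have $H_a=H/\sqrt{\kappa_a}$ and $\Phi^a=2\sqrt{\kappa_a}\,z\,dx$. The singular part of $B^{aa}$ is $(z/z'+z'/z)\,dx\,dx'/(x-x')^2$, so $B^{aa}(x,x)=\big(\tfrac14x^{-2}+O(x^{-1})\big)dx^2$. Hence
$$(\omega_{1,1},H)=\big(-\tfrac1{16}z^{-5}+O(z^{-3})\big)dx.$$
The other terms of order $\hbar$ that (2) contributes are regular or come from $\omega_{0,3}$, so they are $O(z^{-3})\,dx$.

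Thus (3) forces $\kappa_a=1$ for all $a$. But $\kappa_a$ is two or three times larger for a short root than for a long one. ∎

## 9. The hypotheses are generic

**Proposition 5.**

(i) For any simple group, a simple zero of the discriminant has the form (H1) with $r=1$.

(ii) (H2) holds at a pole with regular semisimple leading coefficient. At any other point of $D$, it holds after modifying $P$ at that point.

(iii) Assume (H1) and (H2), and let $\theta\ne0$ be arbitrary. If $R\neq\emptyset$ and the monodromy of $\mathfrak j$ is transitive on the roots, then $\theta(P_u)\neq0$ for generic $u$.

*Proof.* (i) Let $\mathfrak l$ be the centralizer of the semisimple part of $\Phi(a)$. By the implicit function theorem, a holomorphic gauge transformation moves $\Phi$ into $\mathfrak l$.

Consider a simple factor of $\mathfrak l$ with rank $\ell$ and Coxeter number $\mathsf h$. Its discriminant has degree $\ell\mathsf h$. Its basic invariants have degree at most $\mathsf h$ and vanish at $a$. So its discriminant vanishes to order at least $\ell$.

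Hence $[\mathfrak l,\mathfrak l]=\mathfrak{sl}_2$, and the determinant of this component of $\Phi$ has a simple zero. The component is then conjugate to $(e+\rho(w)f)\,dw$, where $\rho$ has a simple zero. Choose $x$ with $x\,dx^2=\rho\,dw^2$, and rescale by the torus.

(ii) In the first case, $\mathfrak j$ extends across $p$ as a bundle of Cartan subalgebras of $E$.

In general, $\exp\mathcal J_p$ is a connected, commutative and bounded subgroup of the loop group. The orbit of the base point in the affine Grassmannian has projective closure, on which the group acts through a finite-dimensional quotient. Borel's fixed point theorem gives a fixed point. It is a modification of $P$ with $\mathcal J_p\subset E_p$.

(iii) Suppose $\theta(P_u)=0$ for all $u$. Then all unnormalized correlation functions of $\mathfrak j$-valued currents vanish. Assume inductively that they still vanish when up to $k$ arbitrary currents are inserted as well.

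Insert one more current $j_X(x)$, with $X$ in the $\mathfrak{sl}_2$ at some $a\in R$. Its Taylor coefficients at $a$ insert the vectors $X_{-n}\mathbf 1$. These lie in $\mathcal F$ by [LW], so they are iterated residues of $\mathfrak j$-valued currents. The new correlation function therefore vanishes.

This $\mathfrak{sl}_2$ contains a root space of $\mathfrak j$. By analytic continuation and transitivity, the vanishing holds for every root space, which completes the induction. So all derivatives of $\theta$ vanish at $P$, and $\theta=0$, a contradiction. ∎

By Kostant's section, every collection of meromorphic differentials of the degrees of the basic invariants is the characteristic of a Higgs field. So for simply laced $G$, Theorem A quantizes every such spectral datum with full Weyl monodromy whose discriminant has at least one zero, and only simple zeros, away from the poles. The poles themselves are arbitrary.
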